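\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{condition}[equation]{Condition}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\providecommand{\set}[1]{\{#1\}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

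\begin{document}
\title[Hessian estimates and adjoint solutions]
{Sharp Hessian and weak type-$(1,1)$ estimates for non-divergence form operators with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Aleksandrov's estimate that controls the whole Hessian, with a constant depending only on the dimension $n$. It implies that, for uniformly elliptic operators in non-divergence form with measurable coefficients, second derivatives of solutions are integrable to the power $1/(n+1)$ against every nonnegative adjoint solution $W$, whatever the ellipticity ratio. For $n\ge 3$ this exponent is optimal, and we determine which integrals of the form $\int\abs{D^2u}^pW^\sigma$ can be estimated for all ellipticity ratios. For $n=2$ we prove the weak type-$(1,1)$ estimate with respect to $W\,dx$ for all measurable coefficients, up to the boundary of an arbitrary bounded open set.
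\end{abstract}
\maketitle

\section{Introduction and main results}

Let $n\ge2$ and $B_r=B(0,r)\subset\bR^n$. We study the operator
\[
\cL u=\sum_{i,j=1}^n a^{ij}(x)D_{ij}u,
\]
where $\bA=(a^{ij})$ is measurable, symmetric, and nonnegative definite. We call $\bA$ uniformly elliptic if
\begin{equation}\label{ell}
\lambda\bI\le\bA(x)\le\Lambda\bI
\end{equation}
for some constants $0<\lambda\le\Lambda$. This is assumed only where we say so.

\begin{definition}
An \emph{adjoint solution} is a measurable function $W\ge0$ on $B_2$ such that $W\bA\in L^1(B_2)$ and $\int W\cL\varphi=0$ for all $\varphi\in C_c^\infty(B_2)$. We write $W(E)=\int_EW$. A function $u\in C(\overline\Omega)$ is \emph{admissible} in an open set $\Omega$ if either $u\in C^2(\Omega)$, or \eqref{ell} holds and $u\in W^{2,n}_{loc}(\Omega)$.
\end{definition}

The question behind this paper is how much of the Calder\'on--Zygmund theory for $\cL$ is left when the coefficients have no regularity. Dong, Escauriaza, and Kim \cite{DEK}, continuing \cite{DK}, proved that $\cL u\mapsto D^2u$ is of weak type-$(1,1)$ in $C^{1,1}$ domains when $\bA$ has Dini mean oscillation. Escauriaza \cite{Es94} had shown that this can fail for continuous $\bA$. He also found that, for $\bA\in\mathrm{VMO}$, the interior estimate is restored if $dx$ is replaced by $W\,dx$. The constants in these results depend on the oscillation of $\bA$.

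For measurable $\bA$ satisfying \eqref{ell}, Lin \cite{Lin} proved that $D^2u\in L^\varepsilon$ for some $\varepsilon>0$; see also Evans \cite{Ev}. This exponent must tend to zero as $\Lambda/\lambda\to\infty$, by an example of Armstrong, Silvestre, and Smart \cite{ASS}. Mooney \cite{Mo} obtained a lower bound of order $(\lambda/\Lambda)^{n-1}$, and Nascimento and Teixeira \cite{NT} recently found the exact exponent for supersolutions in the plane. When $n=3$, even the $W^{1,1}$ estimate fails, as Le, Sun, and Tran \cite{LST} have shown. Without uniform ellipticity, Kim and Lee \cite{KL} obtain logarithmic bounds and show that no power of the Hessian can be estimated in their class. All of these results for rough coefficients refer to Lebesgue measure.

We show that the situation is quite different for Escauriaza's measure $W\,dx$. There is an exponent that depends only on $n$, and it comes from an inequality that needs no ellipticity constants at all. With $\abs{\cdot}$ denoting the operator norm, set
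\[
\cH u:=(\det\bA)\,\abs{\bA^{1/2}D^2u\,\bA^{1/2}}.
\]
Note that $\cH u\ge\frac1n(\det\bA)\abs{\cL u}$, and that $\cH u\ge\lambda^{n+1}\abs{D^2u}$ under \eqref{ell}. Our first result is a maximum principle.

\begin{theorem}\label{thm-max}
Let $\Omega$ be a bounded open set of diameter $d$, and let $\bA$ be positive definite almost everywhere. Suppose that $u,v\in C^2(\Omega)\cap C(\overline\Omega)$ and $h\ge0$ satisfy
\[
u\ge0,\quad \cL u\le0,\quad \cL v\le h\;\text{ in }\Omega,\qquad v\ge0\;\text{ on }\partial\Omega .
\]
Put $c_n=(n+1)/(n^n\abs{B_1})$. Then, for every $x\in\Omega$,
\begin{equation}\label{eq-max}
v^-(x)^{n+1}\le c_n\,d^n\,u(x)\int_\Omega\frac{h^{n+1}}{\cH u},
\end{equation}
provided the integral is finite, where $0/0=0$. If $\Omega$ is a smooth domain, $\bA$ is smooth and positive definite on $\overline\Omega$, and $G\ge 0$ is the Green's function of $-\cL$, then
\begin{equation}\label{eq-green}
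\int_\Omega\cH u(y)^{\frac1n}\,G(x,y)^{1+\frac1n}\,dy\le d\,\big(c_nu(x)\big)^{\frac1n}.
\end{equation}
\end{theorem}

If one keeps only the trace $\cL u$ of the matrix in $\cH u$, then \eqref{eq-green} is equivalent by duality to $\norm{(\det\bA)^{1/n}G(x,\cdot)}_{L^{n/(n-1)}}\le C(n)d$. This is Aleksandrov's estimate \cite{Al}. Thus \eqref{eq-green} extends that estimate from the trace to the full Hessian. The next theorem is the corresponding statement for adjoint solutions. It requires no sign conditions, and $\cL u$ is measured only in $L^1(W\,dx)$.

\begin{theorem}\label{thm-adj}
Let $W$ be an adjoint solution and $T=\int_{B_2}W\tr\bA$. There is a constant $C=C(n)$ with the following properties.
\begin{enumerate}[(a)]
\item If $u$ is admissible in $B_2$, then
\[
\left(\int_{B_1}(\cH u)^{\frac1n}W^{1+\frac1n}\right)^n\le CT^n\left(\int_{B_2}\abs{\cL u}W+T\sup_{B_2}\abs u\right).
\]
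\item If $\Omega\subset B_1$ is open, $u$ is admissible in $\Omega$, and $u=0$ on $\partial\Omega$, then
\[
\left(\int_{\Omega}(\cH u)^{\frac1n}W^{1+\frac1n}\right)^n\le CT^n\int_{\Omega}\abs{\cL u}W.
\]
\end{enumerate}
\end{theorem}

H\"older's inequality gives the following consequence.

\begin{corollary}\label{cor}
Assume \eqref{ell}, and let $\Omega$ and $u$ be as in Theorem~\ref{thm-adj}(b). Then
\begin{equation}\label{eq-univ}
\left(\int_\Omega\abs{D^2u}^{\frac1{n+1}}W\right)^{n+1}\le C(n)\frac{\Lambda^n}{\lambda^{n+1}}\,W(B_2)^n\int_\Omega\abs{\cL u}W.
\end{equation}
If $\sum D_{ij}a^{ij}=0$ in $B_2$, so that one may take $W=1$, then
\begin{equation}\label{eq-divfree}
\left(\int_\Omega\abs{D^2u}^{\frac1n}\right)^{n}\le C(n)\frac{\Lambda^n}{\lambda^{n+1}}\int_\Omega\abs{\cL u}.
\end{equation}
\end{corollary}

For $n\ge3$ both exponents are the best that hold for all ellipticity ratios, even for solutions of the homogeneous equation. In fact, we can describe the whole range of powers.

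\begin{theorem}\label{thm-sharp}
Let $n\ge3$, $0<p\le1$, and $\sigma\ge0$. The following are equivalent.
\begin{enumerate}[(i)]
\item $(n+1)p\le\sigma\le\dfrac{n-p}{n-1}$.
\item For all $0<\lambda\le\Lambda$ there is a constant $C$ such that
\[
\int_{B_{1/2}}\abs{D^2u}^pW^\sigma\le C
\]
whenever $\bA$ is smooth and satisfies \eqref{ell}, $W$ is a smooth positive adjoint solution with $W(B_2)=\abs{B_2}$, and $u\in C^2(B_2)\cap C(\overline B_2)$ satisfies $\cL u=0$ and $\abs u\le1$.
\end{enumerate}
When (i) fails, the counterexamples can be chosen with $\bA=\bI$ and $W=1$ outside $B_{1/2}$. When $p>1/n$, they can be chosen so that, in addition, $W\equiv1$ and $\dv\bA=0$.
\end{theorem}

For $\sigma=1$, condition (i) reads $p\le1/(n+1)$. Multiplying the counterexamples by a fixed cut-off function, we see that for $n\ge3$ there is no weak type-$(1,1)$ estimate with respect to $W\,dx$ whose constant depends only on $n,\lambda,\Lambda$. In the plane there is one. We prove it under a hypothesis that also covers the earlier results.

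\begin{condition}\label{cond}
The matrix $\bA$ satisfies \eqref{ell}, and for each $f\in L^n(B_{3/2})$ there is a solution $z\in W^{2,n}(B_{3/2})\cap W^{1,n}_0(B_{3/2})$ of $\cL z=f$ with $\norm z_{W^{2,n}}\le N\norm f_{L^n}$.
\end{condition}

When $n=2$, this holds for every measurable $\bA$ satisfying \eqref{ell}, with $N=N(\lambda,\Lambda)$; see \cite{Ta}. In any dimension it holds for uniformly elliptic $\bA\in\mathrm{VMO}$; see \cite{CFL}.

\begin{theorem}\label{thm-weak}
Assume Condition~\ref{cond}; for instance, let $n=2$ and let $\bA$ be any measurable matrix satisfying \eqref{ell}. Let $W$ be an adjoint solution and $\Omega\subset B_1$ any open set. If $u$ is admissible in $\Omega$ and vanishes on $\partial\Omega$, then for all $t>0$
\begin{equation}\label{eq-weak}
W\big(\set{x\in\Omega:\abs{D^2u(x)}>t}\big)\le\frac Ct\int_\Omega\abs{\cL u}W,
\end{equation}
where $C=C(n,\lambda,\Lambda,N)$. Moreover, there is $p_0=p_0(n,\lambda,\Lambda)>1$ such that, for $1<p<p_0$ and $u\in W^{2,n}(B_1)$ with compact support,
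\begin{equation}\label{eq-Lp}
\int\abs{D^2u}^pW\le C(n,\lambda,\Lambda,N,p)\int\abs{\cL u}^pW.
\end{equation}
\end{theorem}

For VMO coefficients, \eqref{eq-weak} is due to Escauriaza \cite{Es94} in the interior, and a version for $C^{1,1}$ domains is sketched in \cite[\S3]{DEK}. If $\bA$ has Dini mean oscillation, a nonzero $W$ is locally bounded above and away from zero \cite[Appendix]{DEK}. Hence the unweighted estimate of \cite{DEK} holds with no assumption on $\partial\Omega$.

Section~\ref{sec2} contains the proofs of Theorems~\ref{thm-max} and \ref{thm-adj}. Theorem~\ref{thm-weak} is proved in Section~\ref{sec3} and Theorem~\ref{thm-sharp} in Section~\ref{sec4}. A standard lemma on laminates is proved in the Appendix.

We close with three remarks. First, our results explain the smallness of Lin's exponent. If $W^{-s}$ is locally integrable, then Theorem~\ref{thm-adj} and H\"older's inequality give $D^2u\in L^\varepsilon_{loc}$ with
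\[
\varepsilon=\frac{s}{n+1+ns}.
\]
Some such $s>0$ exists for $W\not\equiv0$ under \eqref{ell}, by Lemma~\ref{lem-fs}. So Lin's estimate follows, and its exponent can degenerate only because $W$ can be small on large sets.

Second, for fixed $\Lambda/\lambda$ the same argument improves $1/(n+1)$ slightly. Hence the ellipticity ratio of our counterexamples has to depend on $(p,\sigma)$. The analogous fixed-ratio problem for Aleksandrov's estimate is Pucci's conjecture, recently solved in \cite{CTW,HW}.

Third, we record the sources of our methods. The proof of Theorem~\ref{thm-max} applies Aleksandrov's lemma to $v+su$ and integrates in $s$. Normal mappings with additional variables were used in other ways by Krylov \cite{Kr} and Tso \cite{Ts} for parabolic equations, and by Brendle \cite{Br} on submanifolds. Our new observation is that a large Hessian of $u$ forces the set of relevant parameters $s$ to be short. In Section~\ref{sec3} we replace the Calder\'on--Zygmund decomposition by an obstacle problem, an idea of Ouyang, Spector, and Stockdale \cite{OSS}; see \cite{CCLZ} for its use with second derivatives. The counterexamples belong to the laminate technique of \cite{MS,CFM,AFS}, applied here to the pair $(D^2u,W\bA)$.

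\section{Proof of Theorems \ref{thm-max} and \ref{thm-adj}}\label{sec2}

We often use the fact that $D^2z=0$ almost everywhere on $\set{z=0}$ when $z\in W^{2,1}_{loc}$.

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem-fs}
Assume \eqref{ell}. There are $r>\frac n{n-1}$ and $C$, depending only on $n,\lambda,\Lambda$, such that every adjoint solution satisfies
\[
\left(\fint_{B(x,\rho)}W^r\right)^{1/r}\le C\fint_{B(x,\rho)}W\qquad\text{whenever }B(x,2\rho)\subset B_2.
\]
\end{lemma}

\begin{proof}
For smooth $\bA$ and $W$, Fabes and Stroock \cite[\S2]{FS} proved the doubling property and this inequality with exponent $\frac n{n-1}$. Gehring's lemma \cite{Ge} then raises the exponent. In general, let $\eta_\varepsilon$ be a standard mollifier and set
\[
W_\varepsilon=W*\eta_\varepsilon+\varepsilon,\qquad
\bA_\varepsilon=\big((W\bA)*\eta_\varepsilon+\varepsilon\lambda\bI\big)/W_\varepsilon .
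\]
Then $\bA_\varepsilon$ is smooth and satisfies \eqref{ell}, and $W_\varepsilon$ solves its adjoint equation in $B_{2-\varepsilon}$. Let $\varepsilon\to0$.
\end{proof}

By approximation, it follows that $\int W\cL\varphi=0$ for every admissible $\varphi$ with compact support in $B_2$. The next lemma is a form of Kato's inequality.

\begin{lemma}\label{lem-kato}
Let $W$ be an adjoint solution and $O\subset B_{3/2}$ an open set. Let $z$ be admissible in $O$ with $W\cL z\in L^1(O)$.
\begin{enumerate}[(i)]
\item If $z\le0$ on $\partial O$, then $\int_{\set{z>0}}W\cL z\le0$.
\item If $z=0$ on $\partial O$, then for each $\varepsilon>0$ there is an admissible $z_\varepsilon$ with compact support in $O$ such that
\[
D^2z_\varepsilon=D^2z\;\text{ a.e. on }\set{\abs z>2\varepsilon},\qquad \int_O\abs{\cL z_\varepsilon}W\le2\int_O\abs{\cL z}W.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Phi$ is smooth and vanishes near $z(\partial O)$, then $\Phi(z)$ is admissible and has compact support in $O$. Hence
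\begin{equation}\label{eq-chain}
\int_OW\Phi'(z)\cL z+\int_OW\Phi''(z)\,\bA Dz\cdot Dz=0.
\end{equation}
Let $\Psi$ be smooth, odd, zero on $[-\varepsilon,\varepsilon]$, and convex on $[0,\infty)$, with $\Psi'=1$ on $[2\varepsilon,\infty)$. For (i), take $\Phi(s)=\Psi(s^+)$ and let $\varepsilon\to0$. For (ii), put $z_\varepsilon=\Psi(z)$. With $\Phi(s)=\Psi(\abs s)$, identity \eqref{eq-chain} gives
\[
\int_O W\abs{\Psi''(z)}\,\bA Dz\cdot Dz\le\int_O\abs{\cL z}W.
\]
Since $\cL z_\varepsilon=\Psi'(z)\cL z+\Psi''(z)\bA Dz\cdot Dz$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-max}}

Aleksandrov's lemma \cite[Lemma~9.2]{GT} states that if $w\in C^2(\Omega)\cap C(\overline\Omega)$ is nonnegative on $\partial\Omega$, then
\begin{equation}\label{eq-alek}
\abs{B_1}\,d^{-n}\,w^-(x)^n\le\int_{\set{D^2w\ge0}}\det D^2w\qquad(x\in\Omega).
\end{equation}
We apply it to $w_s=v+su$ for $s>0$. For $y\in\Omega$, define
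\[
I(y)=\set{s>0:D^2w_s(y)\ge0},\qquad \mathbf P_s(y)=\bA^{1/2}D^2w_s\,\bA^{1/2}(y).
\]
For almost every $y$ and every $s\in I(y)$, we have $\mathbf P_s\ge0$ and $\tr\mathbf P_s=\cL v+s\cL u\le h$. This has two consequences. First, by the arithmetic--geometric mean inequality,
\[
\det D^2w_s\le\frac{h^n}{n^n\det\bA}.
\]
Second, $0\le\mathbf P_s\le h\bI$. Therefore, for $s,s'\in I(y)$,
\[
\abs{s-s'}\,\abs{\bA^{1/2}D^2u\,\bA^{1/2}}=\abs{\mathbf P_s-\mathbf P_{s'}}\le h,
\]
which bounds the length of $I(y)$. Together these give
\[
\int_{I(y)}\det D^2w_s(y)\,ds\le\frac{h(y)^{n+1}}{n^n\,\cH u(y)}.
\]
If $h(y)=0$, the left side vanishes, in agreement with our convention.

Replacing $u$ by $u+\varepsilon$, we may assume $u(x)>0$. Let $m=v^-(x)>0$. We integrate \eqref{eq-alek} over $0<s<m/u(x)$ and use Tonelli's theorem to get
\[
\frac{\abs{B_1}\,m^{n+1}}{(n+1)\,d^n\,u(x)}
=\frac{\abs{B_1}}{d^n}\int_0^{m/u(x)}\big(m-su(x)\big)^n\,ds
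\le\frac1{n^n}\int_\Omega\frac{h^{n+1}}{\cH u}.
\]
This is \eqref{eq-max}.

In the smooth case, let $h\ge0$ be smooth with compact support in the open set $\set{\cH u>0}$. Taking $v(x)=-\int G(x,y)h(y)\,dy$ in \eqref{eq-max}, we obtain
\[
\left(\int_\Omega G(x,\cdot)\,h\right)^{n+1}\le c_nd^nu(x)\int_\Omega\frac{h^{n+1}}{\cH u}.
\]
The duality between $L^{n+1}$ and $L^{(n+1)/n}$ now yields \eqref{eq-green}. \qed

\subsection{Proof of Theorem~\ref{thm-adj}}

Let $D=B_{3/2}$. We claim that for every $u$ admissible in $B_2$,
\begin{equation}\label{eq-core}
\left(\int_{B_1}(\cH u)^{\frac1n}W^{1+\frac1n}\right)^n\le C(n)\,T^n(F+TU),
\end{equation}
where
\[
F=\int_D\abs{\cL u}W,\qquad U=\sup_{\partial D}\abs u.
\]
This implies (a). For (b), we may assume $W\cL u\in L^1(\Omega)$. Apply \eqref{eq-core} to the functions $u_\varepsilon$ of Lemma~\ref{lem-kato}(ii), extended by zero, for which $U=0$. Then let $\varepsilon\to0$, recalling that $D^2u=0$ almost everywhere on $\set{u=0}$.

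\emph{Step 1: reductions.}
We may assume that $u$ is smooth on $\overline D$. To see this, approximate $u$ in $C^2(\overline D)$, or in $W^{2,n}(D)$ using Lemma~\ref{lem-fs}, and apply Fatou's lemma.

Both sides of \eqref{eq-core} depend on $\bA$ and $W$ only through the product $W\bA$. So we may assume that $W=1$, $\bA\in L^1(B_2)$, and $\sum D_{ij}a^{ij}=0$. The matrices $\bA*\eta_\varepsilon+\varepsilon\bI$ satisfy the same equation near $\overline D$, and they converge to $\bA$ in $L^1(D)$ and almost everywhere. By Fatou's lemma again, we may assume that $\bA$ is smooth and positive definite near $\overline D$, and take $T=\int_D\tr\bA$.

Next, write $u=u_1-u_2$, where $u_1,u_2\in C^2(D)\cap C(\overline D)$ solve
\[
\cL u_1=-(\cL u)^-,\quad \cL u_2=-(\cL u)^+\;\text{ in }D,\qquad u_1=u^+,\quad u_2=u^-\;\text{ on }\partial D.
\]
Both functions are nonnegative, and $(\cH u)^{1/n}\le(\cH u_1)^{1/n}+(\cH u_2)^{1/n}$. It therefore suffices to prove \eqref{eq-core} for a nonnegative $u\in C^2(D)\cap C(\overline D)$ with $\cL u$ bounded and nonpositive.

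\emph{Step 2: duality.}
Let $h\ge0$ be smooth and not identically zero, with compact support in $B_1\cap\set{\cH u>0}$. Put $J=\int h^{n+1}/\cH u$, and solve $\cL v=h$ in $D$ with $v=0$ on $\partial D$. By Theorem~\ref{thm-max} and Young's inequality, for every $S>0$,
\[
-v\le C(Ju)^{\frac1{n+1}}\le Su+m\;\text{ in }D,\qquad\text{where } m=C(n)\,(J/S)^{\frac1n}.
\]
Consider
\[
z=v+Su-SU+(m+SU)\left(\tfrac94-\abs x^2\right).
\]
Then $z\le0$ on $\partial D$ and $z>0$ in $B_1$. Also,
\[
\cL z=h+S\cL u-2(m+SU)\tr\bA.
\]
Since $h$ is supported in $\set{z>0}$, Lemma~\ref{lem-kato}(i) gives
\[
\int h\le S(F+2TU)+CT(J/S)^{\frac1n}.
\]
Minimizing over $S$, we find
\[
\left(\int h\right)^{n+1}\le C\,T^n(F+TU)\int\frac{h^{n+1}}{\cH u}.
\]
Letting $h$ approximate $(\cH u)^{1/n}\chi_{B_1}$ proves \eqref{eq-core}. \qed

\section{Weak type-$(1,1)$ estimates}\label{sec3}

In this section we assume Condition~\ref{cond} and write $D=B_{3/2}$ and $X=W^{2,n}(D)\cap W^{1,n}_0(D)$. With $r$ from Lemma~\ref{lem-fs}, set
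\[
p_0=n(1-1/r)>1.
\]
Constants may depend on $n,\lambda,\Lambda,N$. We use the maximum principle and the Krylov--Safonov Harnack inequality for $W^{2,n}$ functions \cite[Theorems 9.1, 9.20, 9.22]{GT}.

\subsection{Two lemmas}

\begin{lemma}\label{lem-whitney}
If $z\in X$, $z\ge0$, and $\abs{\cL z}\le1$, then
\[
\int_{B_1}\abs{D^2z}^{p_0}W\le C\,W(\set{z>0}).
\]
\end{lemma}

\begin{proof}
For $x\in B_1$ with $z(x)>0$, let
\[
\rho=\rho(x)=\min\set{\dist(x,\set{z=0}),\tfrac1{10}}.
\]
We claim that $z\le C\rho^2$ in $B(x,\rho)$. If $\rho=\frac1{10}$, this follows from the maximum principle. Otherwise $z$ has a zero on $\partial B(x,\rho)$, and it follows from the Harnack inequality in $B(x,4\rho)\subset D$.

By cut-off and interpolation, as in the proof of \cite[Theorem~9.11]{GT}, Condition~\ref{cond} implies
\[
\norm{D^2z}_{L^n(B(x,\rho/2))}\le C\norm{\cL z}_{L^n(B(x,\rho))}+C\rho^{-2}\norm z_{L^n(B(x,\rho))}\le C\rho.
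\]
Since $p_0/n+1/r=1$, H\"older's inequality and Lemma~\ref{lem-fs} give, for $B=B(x,\rho/2)$,
\[
\fint_B\abs{D^2z}^{p_0}W\le\left(\fint_B\abs{D^2z}^n\right)^{p_0/n}\left(\fint_BW^r\right)^{1/r}\le C\fint_BW.
\]
These balls lie in $\set{z>0}$. By Besicovitch's theorem, a subfamily with bounded overlap covers $B_1\cap\set{z>0}$. We sum over this subfamily and use that $D^2z=0$ almost everywhere on $\set{z=0}$.
\end{proof}

\begin{lemma}\label{lem-obstacle}
Let $0\le f\in L^n(D)$. For every $t>0$ there is a nonnegative $z_t\in X$ such that, with $E_t=\set{z_t>0}$,
\[
\cL z_t=\mu_t-f,\qquad 0\le\mu_t\le t,\qquad \mu_t=t\;\text{ a.e. on }E_t.
\]
Moreover, $z_t\le z_s$ for $s<t$, and
\begin{equation}\label{eq-mass}
t\,W(E_t)\le\int_{E_t}fW.
\end{equation}
\end{lemma}

\begin{proof}
The embedding $X\subset C(\overline D)$ is compact. So Condition~\ref{cond} and Schauder's fixed point theorem provide a solution $z^\varepsilon\in X$ of
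\[
\cL z^\varepsilon=t\min\set{(z^\varepsilon)^+/\varepsilon,1}-f.
\]
On $\set{z^\varepsilon<0}$ we have $\cL z^\varepsilon\le0$, so this set is empty. The family $z^\varepsilon$ is bounded in $X$. Along a sequence $\varepsilon\to0$ it converges weakly in $X$ and uniformly to a function $z_t$, which has the first three properties.

If $s<t$, then $\set{z_t>z_s}\subset E_t$, and on this set $\cL(z_t-z_s)=t-\mu_s\ge0$. By the maximum principle it is empty. Finally, \eqref{eq-mass} is Lemma~\ref{lem-kato}(i) applied to $z_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-weak}}

By Lemma~\ref{lem-kato}(ii), we may assume that $u$ has compact support in $B_1$. Splitting $\cL u$ into its positive and negative parts, it then suffices to estimate $D^2u$ in $B_1$ when $u\in X$ and $-\cL u=f\ge0$.

For $s>0$, the function $(z_{s/2}-z_s)/s$ satisfies the hypotheses of Lemma~\ref{lem-whitney} and vanishes outside $E_{s/2}$. Hence
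\[
\norm{D^2(z_{s/2}-z_s)}_{L^{p_0}(B_1,W\,dx)}\le Cs\,W(E_{s/2})^{1/p_0}.
\]
Since $\abs{\cL(z_s-u)}\le s$, we have $z_s\to u$ in $X$ as $s\to0$. Summing over $s=2^{-k}t$, $k\ge0$, thus bounds $D^2(u-z_t)$ in $L^{p_0}(B_1,W\,dx)$. Outside $E_t$ we have $D^2z_t=0$ almost everywhere. So Chebyshev's inequality gives
\begin{equation}\label{eq-dist}
W\big(B_1\cap\set{\abs{D^2u}>t}\big)\le W(E_t)+C\left(\sum_{k=1}^\infty2^{-k}\,W(E_{2^{-k}t})^{1/p_0}\right)^{p_0}.
\end{equation}
By \eqref{eq-mass}, $W(E_{2^{-k}t})\le2^kt^{-1}\int fW$. As $p_0>1$, the series converges, and \eqref{eq-weak} follows.

Now let $1<p<p_0$. From \eqref{eq-mass} we also get $tW(E_t)\le2\int(f-t/2)^+W$, and therefore
\[
\int_0^\infty t^{p-1}W(E_t)\,dt\le C\int f^pW.
\]
We integrate \eqref{eq-dist} against $t^{p-1}dt$ and use Minkowski's inequality. Since $\sum_k2^{-k+kp/p_0}<\infty$, this proves \eqref{eq-Lp}. \qed

\section{Proof of Theorem \ref{thm-sharp}}\label{sec4}

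Throughout this section $n\ge3$. We first construct the counterexamples at the level of diagonal matrices, and then realize them by smooth functions.

\subsection{Laminates}

A \emph{state} is a pair $S=(m,b)\in\bR^n\times(0,\infty)^n$ with $\sum m_ib_i=0$. It represents the values $D^2u=\diag m$ and $W\bA=\diag b$. We put $\xi_i=m_ib_i$, so that $\sum\xi_i=0$, and we also write $S=[\xi,b]$. Let $\one=(1,\dots,1)$.

Given an index $j$ and positive numbers $s=(s_i)_{i\ne j}$, let $S^{j,s}$ be the state obtained as follows. Multiply $\xi_i$ and $b_i$ by $s_i$ for $i\ne j$, keep $b_j$, and replace $\xi_j$ by $-\sum_{i\ne j}s_i\xi_i$. If $0<\theta<1$ and $\theta s'_i+(1-\theta)s''_i=1$ for all $i\ne j$, we say that $S$ \emph{splits in direction $j$} into $S'=S^{j,s'}$ and $S''=S^{j,s''}$, with weights $\theta$ and $1-\theta$. In that case
\[
(m,b)=\theta(m',b')+(1-\theta)(m'',b''),
\]
and the three states have the same $b_j$ and the same $m_i$ for $i\neq j$.

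A \emph{laminate} is a finite binary tree of splittings. The weight of a leaf is the product of the weights along its branch. We write $S\xrightarrow{\theta}S'$ if there is a laminate with root $S$ in which the leaves equal to $S'$ have total weight at least $\theta>0$. We need two properties of this relation.

\begin{enumerate}[(A)]
\item Relations can be composed, and their weights multiply. They are preserved by permutations of the indices, by multiplication of $\xi$ by a positive number, and by multiplication of the $b_i$ by arbitrary positive numbers at fixed $\xi$.
\item If $\xi$ and $\xi'$ have zero sum and nonzero entries, then $[\xi,\one]\xrightarrow{\theta}[\xi',b]$ for some $\theta$ and $b$.
\end{enumerate}
Property (A) is immediate. For (B), note that any $s'$ occurs in a splitting if $\theta$ is small. So one splitting suffices when the signs of $\xi$ and $\xi'$ differ in at most one place. Since $n\ge3$, any two nonconstant sign patterns are joined by changes of a single sign through nonconstant patterns.

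We call $(\theta,\beta,\tau)$ a \emph{cycle} at a vector $\xi^0\ne0$ of zero sum if
\[
[\xi^0,\one]\xrightarrow{\theta}[\beta\tau\xi^0,\beta\one].
\]
Thus a cycle multiplies $m$ by $\tau$ and $b$ by $\beta$.

\begin{proposition}\label{prop-cycle}
Let $0<p\le1$ and $\sigma\ge0$.
\begin{enumerate}[(i)]
\item If $(n-1)\sigma+p>n$, then at every $\xi^0$ there is a cycle with $\beta>1$ and $\theta\beta^\sigma\tau^p>1$.
\item If $\sigma<(n+1)p$, then at some $\xi^0$ there is a cycle with $\theta\beta^\sigma\tau^p>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Split in direction $j$ with all $s_i'$ equal to a number $s>1$ and with weight $1/(2s)$. This multiplies $\xi$ by $s$. Doing it for $j=1,\dots,n$ in turn gives the cycle $((2s)^{-n},s^{n-1},s)$. Take $s$ large.

(ii) Let $q=(\sigma-p)/n$ and $\delta=p-q$, so that $0<\delta\le1+\frac1n$. Define
\[
\norm\xi=\sum_i\xi_i^+,\qquad \omega[\xi,b]=(b_1\cdots b_n)^q\,\norm\xi^p.
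\]

\emph{Step 1: a splitting rule.}
Fix $\kappa>1$ close to $1$. We say that $\xi$ has \emph{type 1} if it has one positive entry and $n-1$ negative entries forming, in some order, a geometric progression with ratio $\kappa$. It has \emph{type 2} if it has two positive entries with ratio $\kappa$ and $n-2$ negative entries forming such a progression.

In type 1, call \emph{active} the negative entry of least absolute value. In type 2, call active the smaller positive entry. In both cases the other entries consist of one positive number $Y_+$ and $n-2$ negative numbers in geometric progression, with sum $-Y_-$. The active entry equals $Y_--Y_+$. Introduce coordinates $Z>0$ and $t\in(0,1)$ by
\[
Y_+=\frac{Zt}2,\qquad Y_-=\frac{Z(1-t)}{n-1}.
\]
We split in the active direction, using the factor $t'/t$ for the inactive positive entry and $(1-t')/(1-t)$ for the inactive negative entries. This keeps $Z$ fixed and changes $t$ to $t'$. The factors are affine in $t'$, so any two values of $t'\in(0,1)$ on opposite sides of $t$ define a splitting.

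Four values of the parameter matter. They depend only on $n$ and $\kappa$.
\begin{itemize}
\item At $t=a_-$ and $t=a_+$, the active entry extends the negative progression at its small end and at its large end, respectively.
\item At $t=c_+$ and $t=c_-$, the active entry equals $Y_+/\kappa$ and $\kappa Y_+$, respectively.
\end{itemize}
As $\kappa\to1$, the ratio $Y_+/Y_-$ tends to $\frac{n-1}{n-2}$ in the first case and to $\frac12$ in the second. Hence $a_\pm\to\frac2n$ and $c_\pm\to\frac1n$, and for $\kappa$ close to $1$,
\[
c_-<c_+<a_-<a_+.
\]
A state of type 1 has $t=a_-$, and a state of type 2 has $t=c_+$. In either case we split it into $t'=a_+$ and $t'=c_-$. The two new states have types 1 and 2, respectively. We choose their active entries anew and repeat.

\emph{Step 2: growth of $\omega$.}
In one splitting, $b_1\cdots b_n$ is proportional to $t(1-t)^{n-2}$. Also, $\norm\xi=Y_+$ when the active entry is negative, and $\norm\xi=Y_-$ when it is positive. Thus, up to a common factor, the value of $\omega$ on states of type 1 and type 2 is, respectively,
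\[
g_1(t)=2^{-p}\,t^{q+p}(1-t)^{(n-2)q},\qquad g_2(t)=(n-1)^{-p}\,t^q(1-t)^{(n-2)q+p}.
\]
A direct computation gives
\[
(\log g_1)'\big(\tfrac2n\big)=\frac{n\delta}2,\qquad(\log g_2)'\big(\tfrac1n\big)=-\frac{n\delta}{n-1}.
\]
Let $P_{ik}$ be the weight of the passage from type $i$ to type $k$, multiplied by the factor by which $\omega$ changes. Put $\alpha=a_+-a_-$, $\gamma=c_+-c_-$, and $\ell=a_+-c_-$. As $\kappa\to1$ we have $\ell\to\frac1n$, and so
\begin{align*}
P_{11}&=\Big(1-\frac\alpha\ell\Big)\frac{g_1(a_+)}{g_1(a_-)}=1-n\alpha\Big(1-\frac\delta2+o(1)\Big),\\
P_{22}&=\Big(1-\frac\gamma\ell\Big)\frac{g_2(c_-)}{g_2(c_+)}=1-n\gamma\Big(1-\frac\delta{n-1}+o(1)\Big),\\
P_{12}P_{21}&=\frac\alpha\ell\,\frac{g_2(c_-)}{g_1(a_-)}\cdot\frac\gamma\ell\,\frac{g_1(a_+)}{g_2(c_+)}=n^2\alpha\gamma\,(1+o(1)).
\end{align*}
It follows that
\[
\det(\bI-P)=-n^2\alpha\gamma\left(\frac{\delta(n+1-\delta)}{2(n-1)}+o(1)\right).
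\]
Fix $\kappa$ so that this is negative. Then the matrix $P$, whose entries are positive, has Perron eigenvalue $\mu>1$.

Start from $[\xi^0,\one]$, with $\xi^0$ of type 1 and $\norm{\xi^0}=1$, and apply the rule for $k$ generations. The weighted sum of $\omega$ over the leaves is at least $c\mu^k$. Each splitting multiplies each $b_i$, and also $\norm\xi$, by a number from a fixed finite set. Moreover, $\xi/\norm\xi$ stays in the finite set $\Xi$ of normalized vectors of types 1 and 2. So the number of distinct states among the leaves grows at most polynomially in $k$. Consequently, there are relations
\begin{equation}\label{eq-grow}
[\xi^0,\one]\xrightarrow{\theta}[c\xi,b],\qquad\xi\in\Xi,\quad c>0,
\end{equation}
with $\theta(b_1\cdots b_n)^qc^p$ as large as we wish.

\emph{Step 3: closing the cycle.}
Let $\pi$ be the cyclic shift of the indices. Using (B), fix for each $\xi\in\Xi$ a relation leading from $\xi$ to $\pi\xi^0$. Appending one of these finitely many relations to \eqref{eq-grow} changes $\theta(b_1\cdots b_n)^qc^p$ by a factor bounded below. Hence there is a relation
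\[
[\xi^0,\one]\xrightarrow{\theta_1}[c\,\pi\xi^0,b]\qquad\text{with}\quad\theta_1(b_1\cdots b_n)^qc^p>1.
\]
By (A), we may compose it with its images under $\pi,\dots,\pi^{n-1}$. The coordinatewise product of $b,\pi b,\dots,\pi^{n-1}b$ is $\beta\one$, where $\beta=b_1\cdots b_n$. We obtain a cycle with this $\beta$, with $\theta=\theta_1^n$, and with $\beta\tau=c^n$. Since $\sigma=nq+p$,
\[
\theta\beta^\sigma\tau^p=(\theta_1\beta^qc^p)^n>1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm-sharp}}

Suppose that (i) holds. Then $(p,\sigma)$ lies in the triangle with vertices $(0,0)$, $(\frac1n,1+\frac1n)$, and $(0,\frac n{n-1})$. The bound in (ii) is trivial at the first vertex. It follows from Theorem~\ref{thm-adj}(a) at the second and from Lemma~\ref{lem-fs} at the third. H\"older's inequality gives (ii).

For the converse, Proposition~\ref{prop-cycle} shows that it is enough to prove the following.
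\begin{equation}\label{eq-claim}
\text{If some cycle satisfies }\theta\beta^\sigma\tau^p>1,\text{ then (ii) fails.}
\end{equation}
Repeat the cycle $k$ times. This gives a laminate with root $(m,b)=(\xi^0,\one)$ in which the state $S_k=(\tau^k\xi^0,\beta^k\one)$ has weight at least $\theta^k$. The vector $b$ of each leaf is a multiple of that of a leaf of the original laminate. Hence all leaves satisfy $\max b_i\le K\min b_i$, with $K$ independent of $k$.

Fix a cube $Q\subset\subset B_{1/2}$, and apply Lemma~\ref{lem-real} of the Appendix with a small $\varepsilon$ depending on $k$. With $\varphi$ and $\mathbf E$ from that lemma, define
\[
\tilde u=\frac12\sum_i\xi_i^0x_i^2+\varphi,\qquad\bB=\bI+\mathbf E,\qquad W=\frac{\tr\bB}n,\qquad\bA=\frac\bB W.
\]
For small $\varepsilon$, we have $(2K)^{-1}\bI\le\bA\le n\bI$ and $W\ge c_k>0$, where $c_k$ does not depend on $\varepsilon$. Since $\dv\bB=0$, the function $W$ is an adjoint solution. A compactly supported divergence-free field has mean zero, so $W(B_2)=\abs{B_2}$. Also, $\abs{\cL\tilde u}\le\varepsilon/c_k$.

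Let $u$ solve $\cL u=0$ in $B_2$ with $u=\tilde u$ on $\partial B_2$. Then $\abs u\le C$, independently of $k$. By the maximum principle, $\abs{u-\tilde u}\le C_k\varepsilon$. Theorem~\ref{thm-adj}(a) therefore gives
\[
\int_{B_1}\abs{D^2(u-\tilde u)}^{1/n}\le C_k\,\varepsilon^{1/n}.
\]
On a subset of $Q$ of measure at least $(1-\varepsilon)\theta^k\abs Q$, we have $D^2\tilde u=\tau^k\diag\xi^0$ and $W=\beta^k$. If $\varepsilon$ is small enough, then $\abs{D^2u}\ge\frac12\abs{D^2\tilde u}$ on at least half of this set. Thus
\[
\int_{Q}\abs{D^2u}^pW^\sigma\ge c\,(\theta\beta^\sigma\tau^p)^k\to\infty.
\]
After dividing $u$ by a fixed constant, this proves \eqref{eq-claim}. By construction, $\bA=\bI$ and $W=1$ outside $Q$.

Finally, let $p>1/n$. Choose $0<\sigma_1<1+\frac1n$ with $(n-1)\sigma_1+p>n$. Proposition~\ref{prop-cycle}(ii), applied to the pair $(\frac1n,\sigma_1)$, gives a cycle with
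\[
\theta_1\beta_1^{\sigma_1}\tau_1^{1/n}>1.
\]
Since (ii) holds for the pair $(\frac1n,1+\frac1n)$, \eqref{eq-claim} shows that $\theta_1\beta_1^{1+1/n}\tau_1^{1/n}\le1$. Hence $\beta_1<1$. It follows that $\tau_1>1$ and $\theta_1\beta_1^{\sigma_1}\tau_1^p>1$. Proposition~\ref{prop-cycle}(i) gives a second cycle at the same $\xi^0$, with $\beta_2>1$ and $\theta_2\beta_2^{\sigma_1}\tau_2^p>1$.

Compose $k$ of these cycles, using the first when the current product of the $\beta$'s is at least $1$ and the second otherwise. This product stays in $[\beta_1,\beta_2]$. So the vectors $b$ of all leaves remain in a fixed compact subset of $(0,\infty)^n$, while the product of the numbers $\theta_i\tau_i^p$ tends to infinity. We may therefore repeat the construction above with $\bA=\bB$ and $W\equiv1$. This yields uniformly elliptic examples with $\dv\bA=0$ and $\int_Q\abs{D^2u}^p\to\infty$. \qed

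\section{Appendix}

The following realization lemma is of a familiar kind; compare \cite{MS,AFS}. We prove it because we need to treat a Hessian and a divergence-free field together. We identify a state $(m,b)$ with the pair of matrices $(\diag m,\diag b)$. A box is a product of bounded open intervals.

\begin{lemma}\label{lem-real}
Consider a laminate with root $(m,b)$, a box $Q$, and $\varepsilon>0$. There are $\varphi\in C_c^\infty(Q)$ and a symmetric matrix field $\mathbf E\in C_c^\infty(Q)$ with $\dv\mathbf E=0$ such that $\mathbf M=\diag m+D^2\varphi$ and $\bB=\diag b+\mathbf E$ have the following properties.
\begin{enumerate}[(i)]
\item $\abs{\tr(\bB\mathbf M)}\le\varepsilon$ in $Q$.
\item Every value of $\bB$ is within distance $\varepsilon$ of the convex hull of the matrices $\diag b'$ of the leaves.
\item For each leaf $S'$, of weight $\theta'$, we have $(\mathbf M,\bB)=S'$ on a finite union of disjoint boxes of total measure at least $(1-\varepsilon)\theta'\abs Q$. The boxes belonging to different leaves are disjoint.
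\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one splitting, since the construction can then be repeated inside the boxes of (iii). Let $S$ split in direction $j$ into $S'$ and $S''$, with weights $\theta$ and $1-\theta$.

By mollifying a step function of mean zero and integrating twice, we find a smooth $1$-periodic function $\chi$ with $-\theta\le\chi''\le1-\theta$. In each period, $\chi''=1-\theta$ on an interval of length close to $\theta$, and $\chi''=-\theta$ on an interval of length close to $1-\theta$. Let $\zeta\in C_c^\infty(Q)$ satisfy $0\le\zeta\le1$, with $\zeta=1$ on a slightly smaller box. For large $R$, put $\psi=R^{-2}\zeta(x)\chi(Rx_j)$, $\varphi=(m_j'-m_j'')\psi$, and
\[
\mathbf E=\sum_{i\ne j}(b_i'-b_i'')\Big(D_{jj}\psi\;e_i\otimes e_i+D_{ii}\psi\;e_j\otimes e_j-D_{ij}\psi\,(e_i\otimes e_j+e_j\otimes e_i)\Big),
\]
with no summation over $j$. Each term is divergence free. Since $b_j'=b_j''$ and $m_i'=m_i''$ for $i\ne j$, we have
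\[
(\mathbf M,\bB)=S+\zeta(x)\chi''(Rx_j)\,(S'-S'')+O(1/R),
\]
with no error term in the smaller box. The main term lies on the segment from $S'$ to $S''$. Along this segment only one factor of each product $m_ib_i$ varies. So $\sum m_ib_i$ is affine there, and it vanishes identically because it vanishes at both ends. Properties (i)--(iii) follow for large $R$.
\end{proof}

\end{document}
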